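\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dx}{\,{\rm d}x}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem{ex}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{\textbf{Liouville and classification theorems \\ for the vectorial $p$-Laplacian in $\R^N$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Liouville theorem of Serrin and Zou is extended to the system $-\Delta_p u=|u|^{q-1}u$ driven by the vectorial $p$-Laplacian. For every $p>1$ and every subcritical $q>p-1$, no nontrivial entire solution has nonnegative components. If $p\geq 2$, none has even one positive component. The proof combines a Picone estimate with a count of concentration points, and it gives universal pointwise bounds. At the critical exponent, each nonnegative solution is shown to be a constant vector times an Aubin--Talenti function, provided that its energy is finite or $p>(N+1)/3$.
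\end{abstract}

\section{Introduction and main results}
We study the system
\begin{equation}\label{prob}
\tag{${\rm P}$}
\left\{
\begin{alignedat}{2}
-\Delta_p u&=F(u)\;\;&&\mbox{in}\;\;\Omega,\\
u&\in\K\;\;&&\mbox{in}\;\;\Omega.
\end{alignedat}
\right.
\end{equation}
Here $\Omega\subseteq\R^N$ is open, $N\geq2$, $1<p<+\infty$, and $\K\subseteq\R^m$ is a closed cone. The operator
$$\Delta_pu:={\rm div}(|Du|^{p-2}Du)$$
is the vectorial $p$-Laplacian, $|Du|$ being the Euclidean norm of the whole Jacobian matrix. The reaction $F$ is homogeneous of degree $q>p-1$ and fulfills conditions ${\rm H_1}$--${\rm H_2}$ below. The model case is the Lane--Emden problem
\begin{equation}\label{model}
-\Delta_pu=|u|^{q-1}u\;\;\mbox{in}\;\;\R^N,\qquad u_1,\dots,u_m\geq0.
\end{equation}
Put $p^*:=\frac{Np}{N-p}$ if $p<N$ and $p^*:=+\infty$ otherwise. When $m=1$, Serrin and Zou \cite{SZ} proved that \eqref{model} has a nontrivial solution exactly when $q\geq p^*-1$. The case $p=2$ is due to Gidas and Spruck \cite{GS}. We ask whether this threshold persists for $m\geq2$.

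Three obstacles appear when $p\neq2$:
\begin{itemize}
\item The components are coupled in the principal part, so the comparison principle behind the method of moving planes is lost.
\item In general neither a component of $u$ nor $|u|$ solves a scalar $p$-Laplace equation. Hence the integral identity of \cite{SZ} does not apply to them.
\item Nothing is assumed at infinity, and $u$ might have infinitely many peaks.
\end{itemize}

For $p=2$, cooperative systems can be treated by moving planes or spheres; see \cite{RZ}, and \cite{DHV} for the critical exponent. Quittner and Souplet \cite{QS} reduce several semilinear systems to a single equation by proving that their components are proportional. For the vectorial $p$-Laplacian, proportionality of the components of first eigenfunctions is shown in \cite{HKL}, and symmetry in bounded domains is studied in \cite{MMSV}. To the best of our knowledge, no Liouville theorem covering the subcritical range was available for \eqref{model} with $m\geq2$ and $p\neq2$. Positive solutions of the scalar critical equation were classified in \cite{CGS} for $p=2$, in \cite{DMMS,V1,Sc,CFR} under a finite energy condition, and in \cite{CMR,O,V2} without it, for suitable $p$.

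Our argument runs as follows. To each solution we attach a \emph{defect} $E\geq0$, which measures how far $u$ is from a scalar function times a constant vector. A Picone identity bounds the integral of $E$ by terms of lower order (Lemma \ref{picone}). This is the quotient device of \cite{BCN}. Without growth conditions it does not force $E=0$. However, the scalar Liouville theorem and the doubling argument of \cite{PQS} show that every point where $u$ or $Du$ is large has a definite amount of defect nearby (Lemma \ref{lower}). Counting such points, we bound the lower order terms by a small multiple of the defect itself, and the two estimates close (Lemma \ref{upper}). The idea of playing the number of concentration points against a small dissipation, in order to reach a known Liouville theorem, occurs for parabolic equations in the work of Quittner \cite{Q}.

We fix a unit vector $e\in\R^m$ such that $\xi\cdot e\geq0$ for all $\xi\in\K$, and we assume the following.
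\begin{itemize}
\item[$\underline{\rm H_1}$] $F:\K\to\R^m$ is continuous, $F(t\xi)=t^qF(\xi)$ for all $t\geq0$, where $q>p-1$, and $F(\xi)\cdot\xi>0$ for all $\xi\in\K\setminus\{0\}$.
\item[$\underline{\rm H_2}$] For every $\xi\in\K$,
$$|\xi|^2\,F(\xi)\cdot e\geq(\xi\cdot e)\,F(\xi)\cdot\xi.$$
\end{itemize}
Condition ${\rm H_2}$ says that the part of $F(\xi)$ orthogonal to $\xi$ does not point away from $e$. No variational structure is required.

By a \emph{solution} we mean a weak solution in $W^{1,p}_{\rm loc}\cap L^\infty_{\rm loc}$. It is of class $C^1$ by Lemma \ref{regularity}. A solution $u$ of \eqref{prob} is called \emph{admissible} in either of these cases:
\begin{itemize}
\item[1)] $\K$ is \emph{acute}, that is, $\xi\cdot e\geq\theta|\xi|$ on $\K$ for some $\theta>0$;
\item[2)] $p\geq2$ and $u\cdot e>0$ in $\Omega$.
\end{itemize}

\begin{ex}
The orthant $[0,+\infty)^m$ is acute, with $e:=(1,\dots,1)/\sqrt m$. Conditions ${\rm H_1}$--${\rm H_2}$ hold for $F(\xi):=g(\xi)\xi$, where $g$ is positive, continuous, and homogeneous of degree $q-1$ on $\K\setminus\{0\}$. If $p<4$ they also hold on $[0,+\infty)^2$ for
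$$F(\xi):=(\xi_1^3+b\,\xi_1\xi_2^2,\;\xi_2^3+b\,\xi_1^2\xi_2),\qquad b\geq1.$$
Indeed, the two sides of ${\rm H_2}$ then differ by $\frac{b-1}{\sqrt2}\,\xi_1\xi_2(\xi_1+\xi_2)(\xi_1-\xi_2)^2$.
\end{ex}

Our first theorem settles the subcritical case.

\begin{thm}\label{main}
Assume ${\rm H_1}$--${\rm H_2}$ and $q<p^*-1$. Then there is $C>0$, independent of $\Omega$, such that every admissible solution of \eqref{prob} satisfies
\begin{equation}\label{universal}
|u(x)|^{\frac{q+1-p}{p}}+|Du(x)|^{\frac{q+1-p}{q+1}}\leq\frac{C}{{\rm dist}(x,\partial\Omega)}\qquad\forall\,x\in\Omega.
\end{equation}
In particular, there is no nontrivial admissible solution in $\R^N$.
\end{thm}

So, for all $m\geq1$ and $p>1$, problem \eqref{model} has a nontrivial solution if and only if $q\geq p^*-1$. Taking a half-space as $\K$, we also see that for $p\geq2$ and subcritical $q$ no entire solution of $-\Delta_pu=|u|^{q-1}u$ has a positive component, whatever the signs of the other components. This appears to be new even for $p=2$.

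At the critical exponent, the scalar equation
\begin{equation}\label{scalar}
-\Delta_pV=V^q,\quad V>0\quad\mbox{in}\;\;\R^N
\end{equation}
is solved by the Aubin--Talenti functions
\begin{equation}\label{bubble}
V(x)=\left(\frac{\lambda^{\frac1{p-1}}N^{\frac1p}\big(\frac{N-p}{p-1}\big)^{\frac{p-1}p}}{\lambda^{\frac p{p-1}}+|x-x_0|^{\frac p{p-1}}}\right)^{\frac{N-p}p},\qquad\lambda>0,\;\;x_0\in\R^N.
\end{equation}

\begin{thm}\label{critical}
Assume ${\rm H_1}$--${\rm H_2}$, $p<N$, and $q=p^*-1$. Let $u\not\equiv0$ be an admissible solution in $\R^N$. Suppose that either
\begin{itemize}
\item[{\rm(i)}] $|u|\in L^{p^*}(\R^N)$, or
\item[{\rm(ii)}] $\K$ is acute and $N<p\,(1+\min\{p,2\})$.
\end{itemize}
Then $u=\kappa^{-\frac1{q+1-p}}\,V\omega$, where $V$ solves \eqref{scalar}, $\omega\in\K$ is a constant unit vector, and $F(\omega)=\kappa\omega$ with $\kappa>0$. Moreover, $V$ has the form \eqref{bubble} if {\rm(i)} holds or $p>\frac{N+1}3$.
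\end{thm}

The inequality in (ii) is true whenever $p>\frac{N+1}3$, because $3p-1\leq p^2+p$. The cases that we do not reach are listed in Remark \ref{left}.

\section{Preliminaries}
We write $B(x,\rho)$ for the open ball of center $x$ and radius $\rho$, and $B_\rho:=B(0,\rho)$. The conjugate exponent of $k>1$ is $k'$. The letter $C$ denotes positive constants that may vary from line to line. Conditions ${\rm H_1}$--${\rm H_2}$ are in force from now on. Set
$$k:=\min\{p,2\},\qquad\tau:=\frac p{q+1-p},\qquad d:=p(\tau+1)=\tau(q+1).$$
Then $d>k>1$, and
\begin{equation}\label{sub}
d>N\iff q<p^*-1.
\end{equation}
Given a $C^1$ map $u$, define
$$w:=u\cdot e,\qquad a:=|Du|^{p-2},\qquad G:=|Du|^{p-k}|u|^k,\qquad M:=|u|^{\frac1\tau}+|Du|^{\frac1{\tau+1}}.$$
Products such as $aDu$ or $a|\nabla w|^2$ are taken to be zero where $Du=0$. The function $M$ is the left-hand side of \eqref{universal}, and
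\begin{equation}\label{GM}
G\leq M^{d-k}.
\end{equation}
For $y\in\Omega$ and $\lambda>0$, the rescaling
\begin{equation}\label{scaling}
\tilde u(z):=\lambda^{-\tau}u(y+z/\lambda)
\end{equation}
preserves admissible solutions, and $\tilde M(z)=\lambda^{-1}M(y+z/\lambda)$.

We will twice use the inequality
\begin{equation}\label{pointwise}
a\,t\leq\Lambda^{\frac{2-k}k}\,(a\,t^2)^{\frac1{k'}}\,|Du|^{\frac{p-k}k}.
\end{equation}
If $p\geq2$, it is an identity for all $t\geq0$. If $p<2$, it holds for $0\leq t\leq\Lambda|Du|$, because $a\,t=(a\,t^2)^{1/p'}(t/|Du|)^{(2-p)/p}$.

The next result is the interior regularity theorem for the $p$-Laplace system \cite{U,To}. For all $p>1$ it follows, for instance, from \cite{DKS}, on writing $f$ as the divergence of a H\"older continuous field.

\begin{lemma}\label{regularity}
Let $u\in W^{1,p}(B_2;\R^m)$ weakly solve $-\Delta_pu=f$, with $|u|+|f|\leq A$ in $B_2$. Then $\|u\|_{C^{1,\alpha}(B_1)}\leq C$, where $\alpha\in(0,1)$ and $C$ depend only on $N,m,p,A$.
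\end{lemma}

We need the following known facts about scalar equations.

\begin{lemma}\label{known}
\begin{itemize}
\item[{\rm(a)}] {\rm\cite{Tr}} A continuous weak solution $v\geq0$ of $-\Delta_pv\geq0$ in $\R^N$ is either positive or identically zero.
\item[{\rm(b)}] {\rm\cite{SZ}} If $p-1<q<p^*-1$, then \eqref{scalar} has no $C^1$ weak solution.
\item[{\rm(c)}] Let $p<N$, $q=p^*-1$, and let $V$ be a $C^1$ weak solution of \eqref{scalar}. Then $V$ has the form \eqref{bubble} if $V\in L^{p^*}(\R^N)$ and $|\nabla V|\in L^p(\R^N)$ {\rm\cite{DMMS,V1,Sc,CFR}}, or if $p>\frac{N+1}3$ {\rm\cite{O}}.
\end{itemize}
\end{lemma}

Finally, here is the doubling lemma of \cite{PQS}, in the form that we use.

\begin{lemma}\label{doubling}
Let $L>0$, $M(x)>0$, and let $M$ be continuous on the closure of $B(x,2L/M(x))$. Then there is a point $y$ such that $M(y)\geq M(x)$,
$$B(y,L/M(y))\subseteq B(x,2L/M(x)),\quad\mbox{and}\quad M\leq2M(y)\;\;\mbox{in}\;\;B(y,L/M(y)).$$
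\end{lemma}
\begin{proof}
Start from $x_0:=x$. As long as possible, pick $x_{i+1}\in B(x_i,L/M(x_i))$ with $M(x_{i+1})>2M(x_i)$. Since $M(x_i)\geq2^iM(x)$, all these balls lie in $B(x,2L/M(x))$, where $M$ is bounded. So the process stops, and its last point is the required $y$.
\end{proof}

\section{The defect of a solution}
\subsection{Estimates from above}
Let $u$ be admissible. In both cases 1) and 2) we have $\{w=0\}=\{u=0\}$, and $|u|/w$ is bounded on $S\cap\{w>0\}$ for every compact $S\subseteq\Omega$. Define
$$Z:=Du-u\otimes\frac{\nabla w}w,\qquad E:=a|Z|^2\qquad\mbox{on}\;\;\{w>0\},$$
and put $Z:=0$, $E:=0$ on $\{w=0\}$. We call $E$ the \emph{defect} of $u$. It is locally bounded, because
\begin{equation}\label{Zbound}
|Z|\leq(1+|u|/w)\,|Du|\qquad\mbox{on}\;\;\{w>0\}.
\end{equation}
Under \eqref{scaling} one has $\tilde E(z)=\lambda^{-d}E(y+z/\lambda)$.

On $\{u\neq0\}$, write $u=v\omega$ with $v:=|u|$. Then $Du=\omega\otimes\nabla v+vD\omega$, and the columns of $D\omega$ are orthogonal to $\omega$. Therefore
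\begin{equation}\label{polar}
E=a\,v^2|D\omega|^2+a\left|\nabla v-v\,\frac{\nabla w}w\right|^2.
\end{equation}

\begin{lemma}\label{picone}
Let $u$ be an admissible solution and let $0\leq\eta\in C^1_c(\Omega)$. Then
\begin{equation}\label{cacc}
\int\eta^kE\dx\leq C\left(\int_{\{\nabla\eta\neq0\}}\eta^kE\dx\right)^{\frac1{k'}}\left(\int G|\nabla\eta|^k\dx\right)^{\frac1k},
\end{equation}
and consequently
\begin{equation}\label{cacc2}
\int\eta^kE\dx\leq C\int G|\nabla\eta|^k\dx.
\end{equation}
Moreover,
\begin{equation}\label{log}
\int_{\{w>0\}}\eta^k\,\frac{a|\nabla w|^2}{w^k}\dx\leq C\int|Du|^{p-k}|\nabla\eta|^k\dx.
\end{equation}
The constants depend only on $p$ and, if $p<2$, on $\theta$.
\end{lemma}
\begin{proof}
For $\epsilon>0$ put $w_\epsilon:=w+\epsilon$ and $Z_\epsilon:=Du-u\otimes\nabla w/w_\epsilon$. Test \eqref{prob} with
$$\phi:=\eta^k\left(u-\frac{|u|^2}{w_\epsilon}\,e\right).$$
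Since
$$Du:D\left(u-\frac{|u|^2}{w_\epsilon}\,e\right)=|Du|^2-2\,(u^TDu)\cdot\frac{\nabla w}{w_\epsilon}+|u|^2\,\frac{|\nabla w|^2}{w_\epsilon^2}=|Z_\epsilon|^2,$$
condition ${\rm H_2}$ gives
\begin{equation*}
\begin{split}
\int\eta^ka|Z_\epsilon|^2\dx&+k\int\eta^{k-1}a\,(u^TZ_\epsilon)\cdot\nabla\eta\dx\\
&=\int\eta^k\left(F(u)\cdot u-\frac{|u|^2}{w_\epsilon}\,F(u)\cdot e\right){\rm d}x
\leq\int\eta^k\,\frac\epsilon{w_\epsilon}\,F(u)\cdot u\dx.
\end{split}
\end{equation*}
Let $\epsilon\to0^+$. The last integral tends to zero, because $u=0$ on $\{w=0\}$. On that set $Z_\epsilon=Du=0$ almost everywhere. Elsewhere $Z_\epsilon$ obeys the bound \eqref{Zbound} and tends to $Z$. By dominated convergence,
$$\int\eta^kE\dx\leq k\int\eta^{k-1}a|Z|\,|u|\,|\nabla\eta|\dx.$$
Now apply \eqref{pointwise} with $t:=|Z|$. If $p<2$ the cone is acute, and we may take $\Lambda:=1+1/\theta$. The integrand on the right is thus at most $C(\eta^kE)^{1/k'}G^{1/k}|\nabla\eta|$. H\"older's inequality yields \eqref{cacc}. Inequality \eqref{cacc2} follows, since its left-hand side is finite.

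Next, ${\rm H_1}$--${\rm H_2}$ imply $F(u)\cdot e\geq0$. Testing with $\eta^kw_\epsilon^{1-k}e$ and using \eqref{pointwise} with $t:=|\nabla w|\leq|Du|$, we get
\begin{equation*}
\begin{split}
(k-1)\int\eta^k\,\frac{a|\nabla w|^2}{w_\epsilon^k}\dx&\leq k\int\eta^{k-1}w_\epsilon^{1-k}a|\nabla w|\,|\nabla\eta|\dx\\
&\leq k\int\left(\eta^k\,\frac{a|\nabla w|^2}{w_\epsilon^k}\right)^{\frac1{k'}}|Du|^{\frac{p-k}k}|\nabla\eta|\dx.
\end{split}
\end{equation*}
H\"older's inequality and monotone convergence give \eqref{log}.
\end{proof}

\subsection{Estimates from below}
We first identify the limits of solutions whose defect tends to zero. The limit need not be admissible, since in case 2) its component along $e$ may vanish identically. Estimate \eqref{log} is what excludes sign-changing scalar limits.

\begin{lemma}\label{rigidity}
Let $u_j$ be admissible solutions in $B_j$, with defects $E_j$. Suppose that $u_j\to u$ in $C^1_{\rm loc}(\R^N)$, that $E_j\to0$ in $L^1_{\rm loc}(\R^N)$, and that $u\not\equiv0$. Then
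$$u=\kappa^{-\frac1{q+1-p}}\,V\omega,$$
where $V$ solves \eqref{scalar}, $\omega\in\K$ is a constant unit vector, and $F(\omega)=\kappa\omega$ with $\kappa>0$.
\end{lemma}
\begin{proof}
The map $u$ solves \eqref{prob} in $\R^N$. Put $v:=|u|$, and $\omega:=u/v$ on $\{v>0\}$. The subscript $j$ marks the quantities associated with $u_j$.
\vskip2pt
\noindent\emph{Claim 1.} $D\omega=0$ on $\{v>0\}$.
\vskip2pt
\noindent This is clear at points where $Du=0$. Near a point where $v>0$ and $Du\neq0$, the functions $a_jv_j^2|D\omega_j|^2$ converge uniformly to $av^2|D\omega|^2$. By \eqref{polar} they do not exceed $E_j$, so the limit is zero.

Hence $\omega$ is locally constant on $\{v>0\}$, and there $Du=\omega\otimes\nabla v$.
\vskip2pt
\noindent\emph{Claim 2.} For every $R>0$,
\begin{equation}\label{nodal}
\int_{B_R\cap\{v>0\}}\frac{|\nabla v|^p}{v^k}\dx<+\infty.
\end{equation}
By \eqref{polar}, on $\{v_j>0\}$ we have
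$$\frac{a_j|\nabla v_j|^2}{v_j^k}\leq\frac{2E_j}{v_j^k}+2\left(\frac{v_j}{w_j}\right)^{2-k}\frac{a_j|\nabla w_j|^2}{w_j^k}.$$
The factor $(v_j/w_j)^{2-k}$ equals $1$ if $p\geq2$, and it is at most $\theta^{k-2}$ if $p<2$. Fix $\delta>0$ and integrate over $B_R\cap\{v\geq\delta\}$, where $v_j\geq\delta/2$ for large $j$. The first term on the right has integral tending to zero. By \eqref{log} and the local boundedness of $\{Du_j\}$, the integral of the second is bounded independently of $\delta$ and of large $j$. On the left, the integrand tends to $|\nabla v|^pv^{-k}$ wherever $\nabla v\neq0$. Fatou's lemma and then $\delta\to0^+$ prove \eqref{nodal}.
\vskip2pt
\noindent\emph{Claim 3.} $v>0$ in $\R^N$.
\vskip2pt
\noindent Put $g:=v^qF(\omega)\cdot\omega$ on $\{v>0\}$ and $g:=0$ elsewhere. Let $\psi\in C^\infty_c(B_R)$ and $\chi_\delta:=\min\{1,(v-\delta)^+/\delta\}$. Testing \eqref{prob} with the Lipschitz map $\psi\chi_\delta\,\omega$ gives
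$$\int\chi_\delta|\nabla v|^{p-2}\nabla v\cdot\nabla\psi\dx+\frac1\delta\int_{\{\delta<v<2\delta\}}\psi\,|\nabla v|^p\dx=\int g\,\psi\chi_\delta\dx.$$
By \eqref{nodal} the middle term is $O(\delta^{k-1})$, and $k>1$. The function $v$ is locally Lipschitz, with $\nabla v=0$ almost everywhere on $\{v=0\}$. Letting $\delta\to0^+$ we obtain $-\Delta_pv=g\geq0$ weakly in all of $\R^N$. Lemma \ref{known}(a) proves the claim.
\vskip2pt
By Claims 1 and 3, $\omega$ is constant. The system now reads $(-\Delta_pv)\,\omega=v^qF(\omega)$. Thus $F(\omega)=\kappa\omega$, where $\kappa=F(\omega)\cdot\omega>0$, and $V:=\kappa^{1/(q+1-p)}v$ solves \eqref{scalar}.
\end{proof}

For a measurable set $S\subseteq\Omega$ we write $\mu(S):=\int_SE\dx$.

\begin{lemma}\label{lower}
Let $q<p^*-1$. There are $L,c_0>0$, independent of $\Omega$ and $u$, with the following property. If $u$ is an admissible solution, $M(x)>0$, and the closure of $B(x,2L/M(x))$ lies in $\Omega$, then
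\begin{equation}\label{mass}
\mu\big(B(x,2L/M(x))\big)\geq c_0\,M(x)^{d-N}.
\end{equation}
\end{lemma}
\begin{proof}
We first show that, for suitable $L,c_0>0$, every admissible solution in $B_L$ satisfies
\begin{equation}\label{normalized}
M(0)=1\;\;\mbox{and}\;\;M\leq2\;\mbox{ in }B_L\quad\implies\quad\mu(B_L)\geq c_0.
\end{equation}
Otherwise there are admissible solutions $u_j$ in $B_j$ with $M_j(0)=1$, $M_j\leq2$, and $\mu_j(B_j)<1/j$. By Lemma \ref{regularity}, a subsequence converges in $C^1_{\rm loc}(\R^N)$. Its limit has $M(0)=1$, so it is nontrivial. Lemma \ref{rigidity} then provides a solution of \eqref{scalar}, against Lemma \ref{known}(b).

Now let $x$ be as in the statement, and let $y$ be given by Lemma \ref{doubling}. Apply \eqref{normalized} to the rescaled map \eqref{scaling} with $\lambda:=M(y)$. This yields
$$\mu\big(B(y,L/M(y))\big)\geq c_0\,M(y)^{d-N}\geq c_0\,M(x)^{d-N},$$
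where the last step uses \eqref{sub}. The ball on the left lies in $B(x,2L/M(x))$.
\end{proof}

\section{Proof of the main results}
\begin{lemma}\label{upper}
Let $q<p^*-1$. There is $C>0$, independent of $\Omega$ and $u$, such that every admissible solution satisfies
$$\mu\big(B(x_0,R/2)\big)\leq CR^{N-d}\qquad\mbox{whenever}\quad\overline{B(x_0,R)}\subseteq\Omega.$$
\end{lemma}
\begin{proof}
We may take $x_0=0$. Let $0<\rho<\rho'\leq R$ and $h:=(\rho'-\rho)/2$.
\vskip2pt
\noindent\emph{Claim.} For every $t\geq2L/h$,
\begin{equation}\label{weak}
\big|B_{\rho+h}\cap\{M>t\}\big|\leq C\,t^{-d}\,\mu(B_{\rho'}).
\end{equation}
Put $r:=2L/t\leq h$. If $x\in B_{\rho+h}$ and $M(x)>t$, then
$$B(x,2L/M(x))\subseteq B(x,r)\subseteq B_{\rho'}.$$
So \eqref{mass} and \eqref{sub} give $\mu(B(x,r))\geq c_0t^{d-N}$. Integrating in $x$ and using Fubini's theorem, we find
$$c_0\,t^{d-N}\,\big|B_{\rho+h}\cap\{M>t\}\big|\leq\int_{B_{\rho+h}}\mu(B(x,r))\dx\leq|B_r|\,\mu(B_{\rho'}),$$
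which is \eqref{weak}.
\vskip2pt
Let $A\geq2L$ and $t_0:=A/h$. From \eqref{weak} it follows that
\begin{equation*}
\begin{split}
\int_{B_{\rho+h}}M^{d-k}\dx&\leq t_0^{d-k}|B_R|+(d-k)\int_{t_0}^{+\infty}t^{d-k-1}\big|B_{\rho+h}\cap\{M>t\}\big|\,{\rm d}t\\
&\leq t_0^{d-k}|B_R|+C\,t_0^{-k}\,\mu(B_{\rho'}).
\end{split}
\end{equation*}
Choose $0\leq\eta\in C^1_c(B_{\rho+h})$ with $\eta=1$ on $B_\rho$ and $|\nabla\eta|\leq2/h$. By \eqref{cacc2} and \eqref{GM},
$$\mu(B_\rho)\leq Ch^{-k}\int_{B_{\rho+h}}M^{d-k}\dx\leq CA^{-k}\mu(B_{\rho'})+CA^{d-k}R^Nh^{-d},$$
where $C$ does not depend on $A$. Fix $A$ so large that $CA^{-k}\leq2^{-d-1}$. For the radii $\rho_i:=(1-2^{-i-1})R$, $i\geq0$, we then have
$$\mu(B_{\rho_i})\leq2^{-d-1}\mu(B_{\rho_{i+1}})+C\,2^{id}R^{N-d}.$$
After $n$ steps,
$$\mu(B_{R/2})\leq2^{-n(d+1)}\mu(B_R)+CR^{N-d}\sum_{i=0}^{n-1}2^{-i}.$$
Since $\mu(B_R)$ is finite, it remains to let $n\to\infty$.
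\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in\Omega$ and $0<R<{\rm dist}(x,\partial\Omega)$. If $M(x)>4L/R$, then Lemmas \ref{lower} and \ref{upper} give
$$c_0\,M(x)^{d-N}\leq\mu\big(B(x,R/2)\big)\leq CR^{N-d}.$$
As $d>N$, in any case $M(x)\leq C/R$. Letting $R\to{\rm dist}(x,\partial\Omega)$ proves \eqref{universal}. If $\Omega=\R^N$, then $R$ is arbitrary, and so $u\equiv0$.
\end{proof}

For the critical exponent we need an a priori estimate. In the scalar case it comes from testing with negative powers of the solution \cite{MP,SZ}. Here a second test function is needed in order to control the whole matrix $Du$.

\begin{lemma}\label{apriori}
Let $\K$ be acute, $p<N$, $q=p^*-1$, and $1<s<p$. Then every solution of \eqref{prob} in $\R^N$ satisfies
$$\int_{B_R\cap\{w>0\}}\big(w^{-s}|Du|^p+w^{p^*-s}\big)\dx\leq CR^{\tau s}\qquad\forall\,R>0.$$
\end{lemma}
\begin{proof}
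Now $\tau=\frac{N-p}p$. Put $\ell:=\tau(p^*-s)=N-\tau s$, so that $\ell-p=\tau(p-s)>0$. Take $0\leq\eta\in C^1_c(B_{2R})$ with $\eta=1$ on $B_R$ and $|\nabla\eta|\leq2/R$. From ${\rm H_1}$--${\rm H_2}$ and $\theta|u|\leq w\leq|u|$ we obtain
\begin{equation}\label{Fbounds}
F(u)\cdot u\leq\theta^{-2}\,w\,F(u)\cdot e,\qquad w^q\leq C\,F(u)\cdot e.
\end{equation}
With $w_\epsilon:=w+\epsilon$, define
\begin{align*}
I_1&:=\int\eta^\ell w_\epsilon^{-s}|Du|^p\dx,&I_2&:=\int\eta^\ell w_\epsilon^{-s}a|\nabla w|^2\dx,\\
I_3&:=\int\eta^\ell w_\epsilon^{1-s}F(u)\cdot e\dx,&T&:=\int\eta^{\ell-1}w_\epsilon^{1-s}|Du|^{p-1}|\nabla\eta|\dx.
\end{align*}
The test function $\eta^\ell w_\epsilon^{1-s}e$ gives $(s-1)I_2+I_3\leq\ell\,T$. The test function $\eta^\ell w_\epsilon^{-s}u$, together with $|u|\leq w_\epsilon/\theta$ and \eqref{Fbounds}, gives
$$I_1\leq\frac s\theta\,(I_1I_2)^{1/2}+\frac1{\theta^2}\,I_3+\frac\ell\theta\,T.$$
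Hence, by the inequalities of Young and H\"older,
$$I_1+I_3\leq CT\leq C\,I_1^{1/p'}\left(\int\eta^{\ell-p}w_\epsilon^{p-s}|\nabla\eta|^p\dx\right)^{1/p}.$$
Absorb $I_1$, use \eqref{Fbounds} again, and let $\epsilon\to0^+$. We arrive at
$$\int_{\{w>0\}}\eta^\ell\big(w^{-s}|Du|^p+w^{p^*-s}\big)\dx\leq C\int\big(\eta^\ell w^{p^*-s}\big)^{\frac{p-s}{p^*-s}}|\nabla\eta|^p\dx.$$
By Young's inequality, the right-hand side is at most
$$\frac12\int\eta^\ell w^{p^*-s}\dx+C\int|\nabla\eta|^\ell\dx.$$
The first term is absorbed, and the second does not exceed $CR^{N-\ell}=CR^{\tau s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}]
We claim that, in both cases,
\begin{equation}\label{growth}
\int_{B_R}G\dx\leq CR^k\qquad\forall\,R>0.
\end{equation}
Throughout the proof, $\eta$ is the cut-off function used in Lemma \ref{apriori}.

Assume (i). H\"older's inequality gives $\int_{B_R}|u|^p\dx\leq CR^p$. Testing with $\eta^pu$, we get
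$$\int_{B_R}|Du|^p\dx\leq C\int_{\R^N}|u|^{p^*}\dx+CR^{-p}\int_{B_{2R}}|u|^p\dx\leq C.$$
Thus $|Du|\in L^p(\R^N)$, and \eqref{growth} follows from H\"older's inequality.

Assume (ii), that is, $\frac{kp}{N-p}>1$. Pick $s\in(1,p)$ with $s\leq\frac{kp}{N-p}$, and put $\beta:=p+\frac{s(p-k)}k$. The choice of $s$ means exactly that $\beta\leq p^*-s$. Lemma \ref{apriori} and H\"older's inequality therefore give $\int_{B_R}w^\beta\dx\leq CR^{N-\tau\beta}$. Since $|u|\leq w/\theta$,
\begin{equation*}
\begin{split}
\int_{B_R}G\dx&\leq C\left(\int_{B_R\cap\{w>0\}}w^{-s}|Du|^p\dx\right)^{\frac{p-k}p}\left(\int_{B_R}w^\beta\dx\right)^{\frac kp}\\
&\leq CR^{\tau s\frac{p-k}p+(N-\tau\beta)\frac kp}=CR^k.
\end{split}
\end{equation*}
This proves \eqref{growth}.

By \eqref{cacc2} and \eqref{growth}, $\mu(\R^N)$ is finite. Then \eqref{cacc} yields
$$\mu(B_R)\leq C\,\mu(\R^N\setminus B_R)^{1/k'}\to0\qquad\mbox{as}\;\;R\to+\infty.$$
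So $E=0$ almost everywhere, and Lemma \ref{rigidity}, applied with $u_j:=u$, gives the stated form of $u$. The last assertion follows from Lemma \ref{known}(c).
\end{proof}

The rescaling method of \cite{PQS} carries Theorem \ref{main} over to systems with convection terms.

\begin{cor}\label{convective}
Let $\K$ be acute, $q<p^*-1$, $0\leq\alpha<q$, $0\leq\gamma<\frac{pq}{q+1}$, and $A>0$. Then there is $C>0$, independent of $\Omega$, with the following property. If $u\in C^1(\Omega;\K)$ weakly solves $-\Delta_pu=f$, where
$$|f-F(u)|\leq A\,(1+|u|^\alpha+|Du|^\gamma)\quad\mbox{a.e. in }\Omega,$$
then $M(x)\leq C\big(1+{\rm dist}(x,\partial\Omega)^{-1}\big)$ for all $x\in\Omega$.
\end{cor}
\begin{proof}
If not, there are $\Omega_j$, $u_j$, $x_j$ with $M_j(x_j)>2j\big(1+{\rm dist}(x_j,\partial\Omega_j)^{-1}\big)$. Lemma \ref{doubling}, with $L:=j$, provides points $y_j$ such that $\lambda_j:=M_j(y_j)>2j$. The corresponding rescaled maps \eqref{scaling} satisfy $\tilde M_j(0)=1$ and, in $B_j$,
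$$\tilde M_j\leq2,\qquad|\Delta_p\tilde u_j+F(\tilde u_j)|\leq C\lambda_j^{-\tau q}\big(1+\lambda_j^{\tau\alpha}+\lambda_j^{(\tau+1)\gamma}\big).$$
The last quantity tends to zero, because $\frac{\tau q}{\tau+1}=\frac{pq}{q+1}$. By Lemma \ref{regularity}, a subsequence converges to a nontrivial solution of \eqref{prob} in $\R^N$. This solution is admissible since $\K$ is acute, which contradicts Theorem \ref{main}.
\end{proof}

\begin{rmk}
Let $F(\xi):=|\xi|^{q-1}\xi$. If $q\geq p^*-1$, then \eqref{scalar} has a solution $V$ (see \cite{SZ}), and $Ve$ is an admissible entire solution. So the exponent in Theorem \ref{main} is sharp. The strict inequality in case 2) is needed as well. Indeed,
$$u(x):=(\cos x_1,\sin x_1,0)$$
has $|u|=|Du|=1$. It therefore solves $-\Delta_pu=|u|^{q-1}u$ for all $p$ and $q$, and its third component is nonnegative.
\end{rmk}

\begin{rmk}\label{left}
Two cases are not settled here. For $p<2$, we do not know whether a single positive component suffices in Theorem \ref{main}; our proof uses acuteness to apply \eqref{pointwise}. At the critical exponent, we do not treat solutions of infinite energy outside condition (ii). Within (ii), Theorem \ref{critical} reduces the system to \eqref{scalar}, so any classification result for the scalar equation applies to the system too.
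\end{rmk}

\begin{thebibliography}{99}
\bibitem{BCN} H. Berestycki, L. Caffarelli, and L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 69--94.

\bibitem{CGS} L. Caffarelli, B. Gidas, and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

\bibitem{CMR} G. Catino, D.D. Monticelli, and A. Roncoroni, \emph{On the critical $p$-Laplace equation}, Adv. Math. \textbf{433} (2023), 109331.

\bibitem{CFR} G. Ciraolo, A. Figalli, and A. Roncoroni, \emph{Symmetry results for critical anisotropic $p$-Laplacian equations in convex cones}, Geom. Funct. Anal. \textbf{30} (2020), 770--803.

\bibitem{DMMS} L. Damascelli, S. Merch\'an, L. Montoro, and B. Sciunzi, \emph{Radial symmetry and applications for a problem involving the $-\Delta_p(\cdot)$ operator and critical nonlinearity in $\R^N$}, Adv. Math. \textbf{265} (2014), 313--335.

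\bibitem{DKS} L. Diening, P. Kaplick\'y, and S. Schwarzacher, \emph{BMO estimates for the $p$-Laplacian}, Nonlinear Anal. \textbf{75} (2012), 637--650.

\bibitem{DHV} O. Druet, E. Hebey, and J. V\'etois, \emph{Bounded stability for strongly coupled critical elliptic systems below the geometric threshold of the conformal Laplacian}, J. Funct. Anal. \textbf{258} (2010), 999--1059.

\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

\bibitem{HKL} R. Hynd, B. Kawohl, and P. Lindqvist, \emph{On the uniqueness of eigenfunctions for the vectorial $p$-Laplacian}, Arch. Math. \textbf{121} (2023), 745--755.

\bibitem{MP} E. Mitidieri and S.I. Pohozaev, \emph{A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities}, Proc. Steklov Inst. Math. \textbf{234} (2001), 1--362.

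\bibitem{MMSV} L. Montoro, L. Muglia, B. Sciunzi, and D. Vuono, \emph{Regularity and symmetry results for the vectorial $p$-Laplacian}, Nonlinear Anal. \textbf{251} (2025), 113700.

\bibitem{O} Q. Ou, \emph{On the classification of entire solutions to the critical $p$-Laplace equation}, Math. Ann. (2025); arXiv:2210.05141.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, and Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I: Elliptic equations and systems}, Duke Math. J. \textbf{139} (2007), 555--579.

\bibitem{Q} P. Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. \textbf{170} (2021), 1113--1136.

\bibitem{QS} P. Quittner and Ph. Souplet, \emph{Symmetry of components for semilinear elliptic systems}, SIAM J. Math. Anal. \textbf{44} (2012), 2545--2559.

\bibitem{RZ} W. Reichel and H. Zou, \emph{Non-existence results for semilinear cooperative elliptic systems via moving spheres}, J. Differential Equations \textbf{161} (2000), 219--243.

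\bibitem{Sc} B. Sciunzi, \emph{Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$}, Adv. Math. \textbf{291} (2016), 12--23.

\bibitem{SZ} J. Serrin and H. Zou, \emph{Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. \textbf{189} (2002), 79--142.

\bibitem{To} P. Tolksdorf, \emph{Everywhere-regularity for some quasilinear systems with a lack of ellipticity}, Ann. Mat. Pura Appl. (4) \textbf{134} (1983), 241--266.

\bibitem{Tr} N.S. Trudinger, \emph{On Harnack type inequalities and their application to quasilinear elliptic equations}, Comm. Pure Appl. Math. \textbf{20} (1967), 721--747.

\bibitem{U} K. Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. \textbf{138} (1977), 219--240.

\bibitem{V1} J. V\'etois, \emph{A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations}, J. Differential Equations \textbf{260} (2016), 149--161.

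\bibitem{V2} J. V\'etois, \emph{A note on the classification of positive solutions to the critical $p$-Laplace equation in $\R^n$}, Adv. Nonlinear Stud. \textbf{24} (2024), 543--552.
\end{thebibliography}
\end{document}
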